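# The reverse Burnett conjecture without symmetry or smallness, up to the first conjugate point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth solution of the Einstein–massless Vlasov system is a high-frequency limit of vacuum spacetimes on compact sets, for as long as the matter geodesics have no conjugate points. No symmetry, smallness, genericity or topological assumption is made. In particular, the reverse Burnett conjecture holds locally for all smooth solutions, and on every compact subset of the radiation-filled Friedmann universes.

## 1. Introduction

A solution of the Einstein–massless Vlasov system is a Lorentzian 4-manifold $(M,g_0)$ with a function $f\ge0$ on the bundle of future null vectors, constant along geodesics, such that
$$\operatorname{Ric}(g_0)=\int f\,p\otimes p\;d\mathrm{vol}(p).$$
We call it *smooth* if $g_0$ and $f$ are smooth and the support of $f$ over each compact set is compact.

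Burnett [B] conjectured in 1989 that high-frequency limits of vacuum metrics solve this system, and asked whether the converse holds. The *reverse Burnett conjecture* ([HL24, Conjecture 1.2], in the formulation of [T24, §1.1]) asserts that every sufficiently regular solution is a limit of vacuum metrics $g_n$, with $g_n\to g_0$ locally uniformly and $\partial g_n\rightharpoonup\partial g_0$ in $L^2_{\rm loc}$.

The best previous results known to me are the following.

- Huneau and Luk [HL18] treat finitely many null dusts, for small data with polarized $U(1)$ symmetry.
- Luk and Rodnianski [LR] need no symmetry or smallness, but allow at most two null dusts.
- Touati [T24] treats finitely many null dusts without symmetry, near Minkowski space. His construction is not uniform in the number of dusts.
- Huneau and Luk [HL25] reach Vlasov fields that are not finite sums of dusts, for small, localized, $U(1)$-symmetric data.

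Wan [W] proves a Riemannian analogue for scalar curvature. Both [T24, §1.1] and [HL25, §1.2.1] state the case of Vlasov matter without symmetry as an open problem. We solve it, and for large data.

**Theorem 1.** *Let $(g_0,f)$ be a smooth solution on $M=[0,1]\times\Sigma$, where $\Sigma$ is a connected 3-manifold, $dt$ is timelike and the slices $\Sigma_t$ are Cauchy. Let $K\subset M$ be compact, and assume:*

> **(NC)** *No null geodesic in $\operatorname{supp}f$ that starts in $J^-(K)\cap\Sigma_0$ has a point in $M$ conjugate to its starting point.*

*Then there are smooth Lorentzian metrics $g_n$ on a fixed neighbourhood of $K$ in $M$ such that*
$$\operatorname{Ric}(g_n)=0,\qquad g_n\to g_0\ \text{uniformly},\qquad \partial g_n\rightharpoonup\partial g_0\ \text{in }L^p\text{ for every }p<\infty.$$

If $\Sigma$ is closed, $K=M$ is allowed.

**Corollary 2.** *The conclusion of Theorem 1 holds:*

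1. *near any compact subset of a spacelike Cauchy surface of any smooth globally hyperbolic solution, and hence near any point of any smooth solution;*
2. *near any compact subset of a radiation-filled Friedmann universe $a(\tau)^2(-d\tau^2+\gamma)$, where $\gamma$ is complete of constant curvature $1,0,-1$ and $a=\sin\tau,\ \tau,\ \sinh\tau$ respectively.*

*Proof.* In case 1, the surface is a level set of a Cauchy temporal function [BS], and (NC) holds in a thin slab around it. In case 2, take $f$ to be a suitably normalized bump function of the modulus of the comoving momentum. Null conjugate points are conformally invariant. They are absent for curvature $\le0$. For curvature $1$ they are a conformal time $\pi$ apart, whereas $0<\tau<\pi$. ∎

**What is not proved.** We do not go past conjugate points. For noncompact $\Sigma$ we approximate on compact sets only. Our convergence is stronger than that stated in [T24, §1.1] and [HL25, Theorem 1.1], but we do not obtain the uniform $L^\infty$ bound on $\partial g_n$ of Burnett's original setting.

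**Method.** As in [HL25], we approximate the Vlasov field by finitely many dust beams and then replace the beams by waves.

For large data, both steps meet a cokernel in the constraint equations. We remove it using the key idea of Sheng's localized deformation theorem [S]; see also [CS]. One solves with an elliptic ansatz that is only Fredholm, and complements its range by finitely many smooth localized deformations. Here these deformations act on the matter, and later on the wave amplitudes. Unique continuation shows that they always suffice, uniformly in the frequency (§4).

We also prove a stability theorem that is uniform in the number of beams, use it to make all beams pairwise transversal (§5), and construct geometric optics expansions to high order (§6). The rescaling of phases in §6 comes from [HL18], and the algebra of the Ricci symbol from [CB69, T24]. The elliptic estimate in Lemma 4 and the splitting with a frequency cutoff in Proposition 10 adapt ideas of Touati [T23].

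We use freely the standard existence, continuation and energy theory for quasilinear wave systems [CB09], and elliptic regularity.

## 2. Setup

We write $\|v\|_s=\|v\|_s(t)$ for the sum of the $L^2(\Sigma_t)$ norms of all *spacetime* derivatives of $v$ of order at most $s$. The future unit normal of $\Sigma_0$ is $\nu$. Trace reversal is $\hat S=S-\frac12(\operatorname{tr}S)g$, and $\xi\odot w=\frac12(\xi\otimes w+w\otimes\xi)$.

### Matter

Identify $\mathcal N=(T^*\Sigma\setminus0)/\mathbb R_+$ with the unit cosphere bundle of an auxiliary metric. Given $g$, each $z=(y,\eta)\in\mathcal N$ determines a *ray* $\gamma_z$: the future null geodesic from $(0,y)$ with $g(\dot\gamma_z,\cdot)|_{T\Sigma_0}=\eta$. For a measure $m\geq0$ on $\mathcal N$, define $T[g,m]$ by
$$\int_M\langle T[g,m],\Psi\rangle\,dV_g=\int_{\mathcal N}\int\Psi(\dot\gamma_z,\dot\gamma_z)\,ds\,dm(z).$$
This tensor is trace-free and divergence-free. By Liouville's theorem, the stress tensor of $f$ is $T[g_0,m]$, where $m$ is the push-forward of $|\eta|f\,dy\,d\eta$. This measure has a smooth density.

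A *beam* $(\varphi,b)$ is the push-forward of $b(y)\,dy$ under $y\mapsto[d\varphi(y)]$. If its rays sweep out an embedded tube, then
$$T=\rho\,du\otimes du,\qquad g^{-1}(du,du)=0,\qquad L\rho+\rho\,\Box u=0. \tag{1}$$
Here $L=\nabla u$ is future directed, and on $\Sigma_0$ we have $u=\varphi$ and $\rho\,|du(\nu)|\,|d\varphi|\sqrt{\det\gamma}=b$, with $\gamma$ the induced metric. In particular, $T(\nu,\cdot)$ on $\Sigma_0$ depends on $g$ only algebraically, through $\gamma$.

### Reduction to closed $\Sigma$

Choose relatively open, relatively compact sets $K\subset\mathcal D'\Subset\mathcal D\subset M$ that contain their own causal past for every metric $C^0$-close to $g_0$. One can take the causal pasts of two nested small neighbourhoods of $K$, for a metric with slightly wider cones. By the limit curve theorem, $\mathcal D$ can be placed in any neighbourhood of $J^-(K)$.

Absence of conjugate points is an open condition on a ray. So we may multiply the measure of $f$ by a cutoff in $y$, equal to $1$ on $\mathcal D\cap\Sigma_0$, to obtain a smooth compactly supported measure $m_0$ all of whose rays have the property in (NC). Every ray that meets $\mathcal D$ starts in $\mathcal D$, so
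$$\operatorname{Ric}(g_0)=T[g_0,m_0]\quad\text{on }\mathcal D.$$

Double a large compact domain of $\Sigma$ and extend $g_0$ arbitrarily, keeping $dt$ timelike. We may thus assume that **$\Sigma$ is closed**, with the field equations required only on $\mathcal D$.

If $m_0=0$ there is nothing to prove. Otherwise its density is positive on an open set. An open piece of a null cone spans the cotangent space, so $T[g_0,m_0]$ is positive definite on the closure of some ball $\Omega\subset\Sigma_0$.

### Patches

Let $B_r\subset\mathbb R^3$ be the ball of radius $r$, and $\mathbb D\subset\mathbb R^2$ the unit disc.

**Lemma 3.** *For each $z_0\in\operatorname{supp}m_0$ there are coordinates $y\in\bar B_4$ on $\Sigma$ and a smooth function $\varphi(y,\omega)$, $\omega\in\bar{\mathbb D}$, with the following properties. The map $(y,\omega)\mapsto[d_y\varphi]$ is a chart of $\mathcal N$ centred at $z_0$. For each $\omega$, the rays $[d_y\varphi]$, parametrized by $t$, embed $[0,1]\times\bar B_4$ in $M$.*

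*Proof.* On $\dot\gamma^\perp/\dot\gamma$ along $\gamma=\gamma_{z_0}$, let $J_0,J_1$ be the Jacobi tensors with initial data $(I,0)$ and $(0,I)$. By (NC), $J_1$ is invertible for $s>0$. The matrix $J_1^{-1}J_0$ equals $s^{-1}(I+O(s^2))$ near $0$ and is bounded elsewhere. Hence $J_0+cJ_1$ is everywhere invertible for large $c$.

Choose $\varphi_0$ with $[d\varphi_0]=z_0$ at the base point, whose level surface has null second fundamental form $cI$ there. Variations of the ray along this surface span $\dot\gamma^\perp/\dot\gamma$ at all times. A variation $J$ across it has $g(J,\dot\gamma)$ equal to a nonzero constant. So the ray map is a local diffeomorphism along $\gamma$, and an embedding near it. Complete $\varphi_0$ to coordinates $(\varphi_0,y^1,y^2)$, put $\varphi=\varphi_0+\omega_1y^1+\omega_2y^2$, then shrink and rescale. ∎

Call the image of $B_1\times\mathbb D$ a *patch*. Fix finitely many patches covering $\operatorname{supp}m_0$. Fix a $C^5$-neighbourhood $\mathcal U$ of $g_0$ among smooth metrics, so small that the embeddings persist and, for $g,g'\in\mathcal U$ and $r=1,2,3$, the closed $g$-tube over $B_r$ lies in the open $g'$-tube over $B_{r+1}$.

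We consider finite sums
$$m=\sum_i\int\operatorname{beam}\big(\varphi_i(\cdot,\omega),b_i(\cdot,\omega)\big)\,d\lambda_i(\omega), \tag{2}$$
where $\varphi_i$ belongs to a patch, $0\le b_i\in C_c^\infty(B_1\times\mathbb D)$, and $\lambda_i$ is a finite positive measure. A smooth density supported in a patch has this form with $\lambda=d\omega$.

From now on, a **solution** is a pair $(g,m)$, with $g\in\mathcal U$ and $m$ as in (2), such that $\operatorname{Ric}(g)=T[g,m]$ on $\mathcal D$ and $T[g,m]$ is positive definite on $\bar\Omega$. Thus $(g_0,m_0)$ is a solution.

### Gauge

For a reference metric $g$ with connection $\nabla$, put
$$W(g')^\mu=g'^{\alpha\beta}(\Gamma'-\Gamma)^\mu_{\alpha\beta},\qquad P(g')=\operatorname{Ric}(g')-\tfrac12\mathcal L_{W(g')}g'.$$
Then
$$-2P(g')=g'^{\alpha\beta}\nabla_\alpha\nabla_\beta g'+Q_{g'}(\nabla g',\nabla g')+Q^0(x,g'), \tag{3}$$
where the symmetric bilinear map $Q_{g'}$ is formed by contractions with $g'^{-1}$. We use two standard facts [CB09].

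**(G1)** A perturbation of the induced data $(\gamma,k)$ of a metric lifts to a perturbation of its full Cauchy data that preserves the lapse, the shift and $W$ on $\Sigma_0$. The lift is a smooth pointwise function of $(\gamma,\partial\gamma,k)$ and of the 1-jets of the given metrics.

**(G2)** Suppose $\operatorname{Ric}(g')-T=\frac12\mathcal L_Vg'$ on $\mathcal D$, with $T$ trace-free and divergence-free. If $V$ and $(\widehat{\operatorname{Ric}}(g')-T)(\nu,\cdot)$ vanish on $\mathcal D\cap\Sigma_0$, then $V=0$ on $\mathcal D$. Indeed, $V$ solves a homogeneous wave equation with zero data. The same holds on $\mathcal D'$, and for the equations linearized at a solution.

## 3. The stress tensor of a beam loses no derivatives

For a function $v$, put $[v]_g=\|v\|_1+\|\Box_gv\|_0$.

**Lemma 4.** *Let $u$ solve the eikonal equation of $g$ on a tube, and let $L=\nabla u$. If $v$ vanishes near the lateral boundary of the tube, then*
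$$[v]_g(t)\le C[v]_g(0)+C\int_0^t[Lv]_g .$$
*For $g\in\mathcal U$, the constant depends only on a $C^3$ bound for $u$ and a lower bound for $|du|$.*

*Proof.* We have $\Box Lv=L\Box v+2\langle\nabla^2u,\nabla^2v\rangle+O(|\partial v|)$. Let $D$ and $\Delta_D$ be the connection and Laplacian of the 2-surfaces on which $t$ and $u$ are constant.

Since $\nabla^2u(L,\cdot)=0$, the tensor $\nabla^\alpha\nabla^\beta u$ lies in the symmetric square of $L^\perp$. This space is spanned by $L$ and the tangent plane of the 2-surface. Hence
$$|\langle\nabla^2u,\nabla^2v\rangle|\lesssim|D^2v|+|\partial Lv|+|\partial v|.$$
Also $\Delta_Dv=\Box v+O(|\partial Lv|+|\partial v|)$. Bochner's formula on each 2-surface, integrated in $u$, gives $\|D^2v\|_0\lesssim\|\Delta_Dv\|_0+\|v\|_1$. Therefore $\|L\Box v\|_0\lesssim[Lv]_g+[v]_g$.

The same bound clearly holds for $Lv$ and $L\partial v$. The $L^2$ transport estimate and Gronwall's inequality finish the proof. ∎

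**Lemma 5.** *Let $g,g'\in\mathcal U$, $h=g'-g$, $s\ge20$, and let $m$ be as in (2). Then*
$$\|T[g',m]-T[g,m]\|_{s-1}(t)\le C\|h\|_s(0)+C\int_0^t\big(\|h\|_s+\|g'^{\alpha\beta}\nabla_\alpha\nabla_\beta h\|_{s-1}\big).$$
*The constant depends only on $s$, finitely many derivatives of $g$ and the $b_i$, the total mass of the $\lambda_i$, and $\|g'\|_{C^{s-3}}$.*

*Proof.* It suffices to treat one beam, uniformly in $\omega$. Use the coordinates $(t,y)$ of its $g_0$-tube. Primes refer to $g'$. Put $w=u'-u$, with norms taken on the $g'$-tube over $B_3$. By the ray equations, $u'$ and $\rho'$ have bounded derivatives up to order $s/2+2$.

Differentiating the eikonal equation gives $L'\partial^Iu'=\Phi_I(g',u')$. Here $\Phi_0=0$, and otherwise $\Phi_I$ is a sum of terms
$$\partial^{I_0}(g'^{-1})\,\partial^{I_1}\partial u'\,\partial^{I_2}\partial u',\qquad I_0+I_1+I_2=I,\quad |I_1|,|I_2|<|I|.$$
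Thus
$$L'\partial^Iw=f_I:=\Phi_I(g',u')-\Phi_I(g,u)-(L'-L)\partial^Iu .$$
Each term of $f_I$ contains a factor $\partial^Jh$ or $\partial^Jw$, and all such factors have $|J|\le\max(|I|,1)$. In every product below, all these factors except one of highest order have order at most $s/2+2$, and so are bounded. The transport estimate for $|I|\le s$ gives
$$\|w\|_s(t)\lesssim\|w\|_s(0)+\int_0^t\|h\|_s .$$

Now let $|I|=s-1$. The only terms of $\Box'f_I$ with $s+1$ derivatives on $h$ or $w$ are bounded multiples of $\Box'\partial^Jh$ and $\Box'\partial^Jw$, with $|J|=s-1$. Choose $\chi$ with $L'\chi=0$, equal to $1$ over $B_2$ and supported over $B_3$. Then
$$[L'(\chi\partial^Iw)]_{g'}\lesssim\sum_{|J|=s-1}[\chi\partial^Jw]_{g'}+\|w\|_s+\|h\|_s+\|g'^{\alpha\beta}\nabla_\alpha\nabla_\beta h\|_{s-1}.$$
At $t=0$ we have $w=0$. Solving (1) for the time derivatives gives $\|w\|_{s+1}(0)+\|\rho'-\rho\|_{s-1}(0)\lesssim\|h\|_s(0)$.

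Lemma 4 and Gronwall's inequality now bound $\sum_I[\chi\partial^Iw]_{g'}$ by the right side of the asserted estimate. This controls $\|\Box'u'-\Box u\|_{s-1}$ on $\{\chi=1\}$, up to an additional term $\|h\|_s$.

Both $\rho$ and $\rho'$ are supported in $\{\chi=1\}$, and
$$(L'+\Box'u')(\rho'-\rho)=-(L'-L)\rho-\rho\,(\Box'u'-\Box u).$$
The transport estimate with $s-1$ derivatives bounds $\|\rho'-\rho\|_{s-1}$ as required. Since $T=\rho\,du\otimes du$, the lemma follows. ∎

## 4. The constraints

The constraint map is
$$\mathsf C(\gamma,k)=\Big(\tfrac12\big(R_\gamma+(\operatorname{tr}k)^2-|k|^2\big),\ \operatorname{div}k-d\operatorname{tr}k\Big)=\widehat{\operatorname{Ric}}(\nu,\cdot).$$
Fix a solution $(g,m)$, with stress tensor $T$ and induced metric $\bar\gamma$. For $U=(\psi,X)$, a function and a vector field on $\Sigma$, put
$$(\gamma,k)^U=\Big(e^{2\psi}\gamma,\ e^{2\psi}\big(k+\mathcal L_X\bar\gamma-\tfrac12(\operatorname{div}_{\bar\gamma}X)\bar\gamma\big)\Big).$$
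At $\gamma=\bar\gamma$, the linearization of $U\mapsto\mathsf C((\gamma,k)^U)$ has principal part $(-2\Delta\psi,\Delta X)$.

Let $\mathcal Y$ be the space of smooth sections of $TM|_{\Sigma_0}$ with compact support in $\Omega$. For $Y\in\mathcal Y$, define a smooth function on $\mathcal N$ by
$$\kappa_Y(z)=\frac{g(\dot\gamma_z(0),Y)}{g(\dot\gamma_z(0),\nu)} .$$
By (1), $T[g,\kappa_Ym](\nu,\cdot)=T(Y,\cdot)$ on $\Sigma_0$.

**Lemma 6.** *Let $\Phi_n(U,Y)=a_n(y,U)\partial^2U+c_n(y,U,\partial U,Y)$ be smooth systems on $\Sigma$ with values in $\mathbb R\oplus T^*\Sigma$. Assume:*

1. *For $Y$ in any finite-dimensional subspace, $a_n$, $c_n$ and their first two derivatives in $(U,\partial U,Y)$ are bounded near $0$, uniformly in $n$.*
2. *The coefficients of $D_U\Phi_n(0)$ converge to those of a smooth operator $\mathsf A$ with principal part $(-2\Delta\psi,\Delta X)$. The convergence is uniform at second order and weak-$*$ at lower orders.*
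3. *$D_Y\Phi_n(0)Y\rightharpoonup-T(Y,\cdot)$ for each $Y$.*

*Then there is a finite-dimensional $\mathcal Y_0\subset\mathcal Y$ such that $D\Phi_n(0):W^{2,4}\times\mathcal Y_0\to L^4$ has a uniformly bounded right inverse for large $n$. If moreover $\Phi_n(0)\to0$ in $L^4$, then $\Phi_n=0$ has a smooth solution for large $n$, with*
$$\|U\|_{W^{2,4}}+|Y|\le C\|\Phi_n(0)\|_{L^4}.$$

*Proof.* The operator $\mathsf A$ is Fredholm. The annihilator of its range consists of smooth sections $V$ with $|\Delta V|\le C(|V|+|\nabla V|)$. By Aronszajn's theorem [A], such a section vanishes identically if it vanishes on $\Omega$.

Since $T$ is positive definite on $\Omega$, the sections $T(Y,\cdot)$ exhaust the smooth sections compactly supported there. So finitely many of them span a complement of the range of $\mathsf A$. This defines $\mathcal Y_0$. If $\mathcal X$ is a closed complement of $\ker\mathsf A$, then $(U,Y)\mapsto\mathsf AU-T(Y,\cdot)$ is an isomorphism $\mathcal X\times\mathcal Y_0\to L^4$.

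On this space, $D\Phi_n(0)$ differs from the isomorphism by a small operator plus a compact one. It therefore has index zero.

Suppose that $D\Phi_n(0)(U_n,Y_n)\to0$ for unit vectors $(U_n,Y_n)$, along a subsequence. We may assume that $Y_n$ converges, and that $U_n$ converges weakly in $W^{2,4}$ and strongly in $C^1$. The limit lies in the kernel of the isomorphism, so it is zero. The elliptic estimate then gives $U_n\to0$ in $W^{2,4}$, a contradiction. So the inverses exist and are uniformly bounded.

The last assertion follows from assumption 1, the embedding $W^{2,4}\subset C^1$, the contraction principle and elliptic regularity. ∎

## 5. From Vlasov matter to transversal beams

**Proposition 7.** *Let $(g,m)$ be a solution.*

**(a)** *Let $m_n$ be given by (2), with $b_i^n\to b_i$ in $C_c^\infty$ and $\lambda_i^n\rightharpoonup\lambda_i$ with bounded mass. Then for large $n$ there are solutions $(g_n,m_n')$ with $m_n'=(1+\kappa_{Y_n})m_n$, such that $Y_n\to0$, $g_n\to g$ and $T[g_n,m_n']\to T[g,m]$ in $C^\infty$.*

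**(b)** *Let $S$ be a smooth symmetric tensor on $M$ with $\operatorname{div}\hat S=0$ on $\mathcal D$. Then there are a smooth symmetric tensor $r$ on $M$ and $Y\in\mathcal Y$ with*
$$\frac{d}{d\delta}\Big|_{\delta=0}\Big(\operatorname{Ric}(g+\delta r)-T[g+\delta r,(1+\delta\kappa_Y)m]\Big)=S\quad\text{on }\mathcal D.$$

*Proof.* (a) Beams depend smoothly on $\omega$, so $T[g,m_n]\to T[g,m]$ in $C^\infty$. Let $(\gamma,k)$ be the data of $g$. Apply Lemma 6 to
$$\Phi_n(U,Y)=\mathsf C((\gamma,k)^U)-T[e^{2\psi}\gamma,(1+\kappa_Y)m_n](\nu,\cdot)-\big(\mathsf C(\gamma,k)-T[g,m](\nu,\cdot)\big).$$
We get solutions $(U_n,Y_n)\to0$, in $C^\infty$ by elliptic regularity. Lift them to Cauchy data by (G1). With these data and with reference metric $g$, we solve
$$P(g')=P(g)+T[g',m_n']-T[g,m]\quad\text{on }M. \tag{4}$$

Put $g^0=g$, and define
$$F^j=T[g^j,m_n']-T[g,m],\qquad P(g^{j+1})=P(g)+F^j,\qquad h^j=g^j-g.$$
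If the data and $\sup_t\|F^j\|_{19}$ are small, then $g^{j+1}$ exists on $M$, is smooth and lies in $\mathcal U$. For $s\ge20$, the energy estimate and the equation give
$$\|h^{j+1}\|_s+\|(g^{j+1})^{\alpha\beta}\nabla_\alpha\nabla_\beta h^{j+1}\|_{s-1}\lesssim\|h^{j+1}\|_s(0)+\|F^j\|_{s-1}+\int_0^t\|F^j\|_{s-1}.$$

Consider the initial terms. By (1), the $t$-derivatives of $F^j$ on $\Sigma_0$ up to order $i$ are determined by those of $g^j$. They in turn determine those of $g^{j+1}$ up to order $i+2$. So the derivatives of $g^j$ on $\Sigma_0$ up to order $s$ are the same for all $j\ge s$. It follows that $\sup_j\|h^j\|_s(0)\to0$ as $n\to\infty$.

Lemma 5 now gives numbers $\delta_{n,s}$, tending to $0$ as $n\to\infty$, with
$$\|F^0\|_{s-1}\le\delta_{n,s},\qquad\|F^{j+1}\|_{s-1}(t)\le\delta_{n,s}+C_s\int_0^t\|F^j\|_{s-1}.$$
Hence $\|F^j\|_{s-1}\le\delta_{n,s}e^{C_st}$ for all $j$.

For $s=20$ and $n$ large, this preserves the smallness needed to continue the iteration. For $s>20$, the constant $C_s$ depends on a $C^{s-3}$ bound for the iterates, which the estimate at level $s-1$ supplies. So the iterates are bounded in every $C^s$ and tend to $g$ as $n\to\infty$, uniformly in $j$.

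The same estimates, applied to consecutive iterates, give for $j>20$
$$\|F^{j+1}-F^j\|_{19}(t)\le C\int_0^t\|F^j-F^{j-1}\|_{19}.$$
Thus the iterates converge to a smooth solution $g_n$ of (4). By (G2), $\operatorname{Ric}(g_n)=T[g_n,m_n']$ on $\mathcal D$. Positivity on $\bar\Omega$ persists for large $n$.

(b) Lemma 6, with $m_n=m$, solves the linearized constraints with right side $\hat S(\nu,\cdot)$. The linearized form of Lemma 5 follows by taking $g'=g+\delta r$ and letting $\delta\to0$. So the same iteration solves the linearization of (4) with source $S$. Since $\operatorname{div}\hat S=0$ on $\mathcal D$, the linearized form of (G2) applies. ∎

Beams from different patches can share rays, which would cause resonances in §6. We avoid this by separating the matter before discretizing it.

**Proposition 8.** *There are solutions $(\bar g,m)$, with $\bar g$ and $T[\bar g,m]$ arbitrarily $C^\infty$-close to $g_0$ and $T[g_0,m_0]$, such that $m$ is a finite sum of beams $(\varphi_A,b_A)$ with pairwise disjoint supports in $\mathcal N$, and each $b_A$ is the square of a smooth function.*

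*Proof.* Use a partition of unity, fine compared with a Lebesgue number of the patches, to write $m_0=\sum_i m_i$. We can arrange that each piece lies in a patch, and that any two pieces whose supports meet lie in a common patch. Choose smooth $\mathbb Z^2$-periodic functions $\beta_i\ge0$, of mean one, with pairwise disjoint supports.

Go through the patches one at a time. At a given patch, write all the pieces supported in it in the form (2) for that patch, and replace $d\omega$ by $\beta_i(n\omega)\,d\omega$. Leave the other pieces unchanged. These measures converge weakly to $d\omega$, so Proposition 7(a) gives a new solution as close as we like to the previous one.

The new pieces are again smooth densities, and their supports have not grown. Those in the given patch are now pairwise disjoint. Fix $n$ and pass to the next patch. After the last patch, all pieces are pairwise disjoint.

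Finally, write each piece in one patch, with density $b_i$. Choose cutoffs $\zeta_i$ in these patches, equal to $1$ on the respective pieces, with disjoint supports in $\mathcal N$. Apply Proposition 7(a) once more, with
$$b_i^n=\zeta_i^2\,(b_i+1/n),\qquad\lambda_i^n=n^{-2}\sum_{\omega\in\mathbb D\cap n^{-1}\mathbb Z^2}\delta_\omega .$$
Different values of $\omega$ in one patch give disjoint beams. Each $(1+\kappa_{Y_n})b_i^n$ is the square of a smooth function. ∎

## 6. Approximate vacuum metrics

Fix $(\bar g,m)$ from Proposition 8, with beams $A=1,\dots,N$. Put $\xi_A=du_A$ and $\mathcal C_A=\operatorname{supp}\rho_A$. Distinct beams share no ray, so $\bar g^{-1}(\xi_A,\xi_{A'})<0$ on the compact set $\mathcal C_A\cap\mathcal C_{A'}$.

### Phases

For $q\in\mathbb Z^N$, put $\xi_q=\sum q_A\xi_A$ and $|q|=\sum|q_A|$. Call $q$ *pure* if it has exactly one nonzero entry, and *mixed* if it has more. Given $d$, replace $\varphi_A$ by $R^A\varphi_A$. This does not change the matter. For $R$ large and $0<|q|\le d$, we have on $\bigcap_{q_A\ne0}\mathcal C_A$:
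$$\xi_q|_{T\Sigma_t}\ne0,\qquad\text{and }\xi_q\text{ is not null if }q\text{ is mixed}. \tag{5}$$
Indeed, the largest index with $q_A\neq0$ dominates $\xi_q$, and the pair of the two largest such indices dominates $\bar g^{-1}(\xi_q,\xi_q)$.

The construction below has a fixed number of steps, and the modes that occur have $|q|$ bounded independently of $R$. We take any $d$ above that bound.

### Amplitudes

Let $Z=(g,Y)$ be near $\bar Z=(\bar g,0)$. It determines beams for $(g,(1+\kappa_Y)m)$, with $\rho_A=a_A^2$ and $a_A$ smooth. For each beam, choose orthonormal vectors $e_1,e_2$ tangent to the level surfaces of $\varphi_A$ in $\Sigma_0$, smoothly in $g$. Parallel transport them along $L_A$.

Let $\mathbb E_A$ be the bundle of trace-free symmetric tensors in their span. Let $\pi_AS\in\mathbb E_A$ be the trace-free part of $S(e_a,e_b)$. Put
$$F_A=2a_A(e_1\otimes e_1-e_2\otimes e_2),\qquad\mathcal T_A=2\nabla_{L_A}+\Box u_A.$$
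Then $\mathcal T_AF_A=0$ and $|F_A|^2=8\rho_A$.

A *profile* is a real finite sum $\sum_qV_q(x)e^{iq\cdot\theta}$, where $\theta\in\mathbb T^N$ and $V_q$ is smooth on $M$ and supported in $\bigcap_{q_A\ne0}\mathcal C_A$. We look for
$$G=g^\varepsilon+\varepsilon\sum_AF_A[Z^\varepsilon]\cos\theta_A+\varepsilon^2G'. \tag{6}$$
Here $Z^\varepsilon=(g^\varepsilon,Y^\varepsilon)$ is a polynomial in $\varepsilon$ with $Z^0=\bar Z$, and $G'$ is a polynomial in $\varepsilon$ whose coefficients are profiles.

We will substitute $\theta_A=u_A[Z^\varepsilon]/\varepsilon$. Accordingly, we compute curvature with $\partial$ replaced by $\partial+\varepsilon^{-1}\sum du_A[Z^\varepsilon]\,\partial_{\theta_A}$. Taylor expansion at fixed $(x,\theta)$ gives $\operatorname{Ric}(G)\sim\sum_{j\ge-1}\varepsilon^jR_j$, with profiles $R_j$.

**Proposition 9.** *One can choose $Z^\varepsilon$ and $G'$ so that $R_{-1}=0$ on $M$ and $R_0=\dots=R_7=0$ on $\mathcal D$.*

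*Proof.* We begin with three algebraic facts.

First, $D\operatorname{Ric}(g)h=-\frac12\Box h+\operatorname{sym}\nabla\operatorname{div}\hat h$, up to terms of order zero. On $Ve^{iq\cdot\theta}$, its leading term is $\varepsilon^{-2}(\Lambda_{\xi_q}V)e^{iq\cdot\theta}$, where
$$\Lambda_\xi V=\tfrac12|\xi|^2V-\xi\odot(\hat V\xi).$$
If $V\in\mathbb E_A$, then
$$D\operatorname{Ric}(Ve^{i\ell\theta_A})=i\ell\varepsilon^{-1}\big(-\tfrac12\mathcal T_AV+\xi_A\odot\operatorname{div}V\big)e^{i\ell\theta_A}+O(1). \tag{7}$$

Second, suppose $\hat S\xi=0$. If $\xi$ is not null, then $S=\Lambda_\xi(2S/|\xi|^2)$. If $\xi=\xi_A$ and $\pi_AS=0$, then $S$ vanishes on $L_A^\perp\times L_A^\perp$. So $S$ lies in $\xi_A\odot T^*M$, which is the range of $\Lambda_{\xi_A}$ and is annihilated by $\pi_A$.

Third, we have the following rule for quadratic terms.

> **(Q)** Let $\xi$ be null, and let $V,V'$ be symmetric, trace-free and annihilate $\xi$. Then every 2-tensor obtained by contracting $V\otimes V'\otimes\xi\otimes\xi$ is a constant multiple of $\langle V,V'\rangle\,\xi\otimes\xi$.

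This holds because every contraction involving $\xi$ vanishes.

*Orders $-1$ and $0$.* Consider (6) with an arbitrary $\varepsilon$-independent $Z$. The term of order $\varepsilon^{-1}$ vanishes, because $\Lambda_{\xi_A}F_A=0$.

By (Q), the self-interaction of wave $A$ is a multiple of $\xi_A\otimes\xi_A$. Its coefficient can be read off from the plane wave $-2\,du\,dv+\gamma_{ab}(u)dx^adx^b$, for which
$$\operatorname{Ric}_{uu}=-\tfrac12\big(\operatorname{tr}\gamma^{-1}\gamma'\big)'-\tfrac14\operatorname{tr}\big((\gamma^{-1}\gamma')^2\big).$$
The mean of the coefficient is therefore $-|F_A|^2/8=-\rho_A$. Together with (7), this shows:

> **(R)** For every $Z$ and $G'$, the mean of $R_0$ is $\operatorname{Ric}(g)-T[g,(1+\kappa_Y)m]$, and its pure modes have the form $\xi_A\odot w$.

*Removing oscillations.* Suppose that all coefficients before $R_j$ vanish on $\mathcal D$. At order $\varepsilon^{j-1}$, the Bianchi identity gives $\hat R_{j,q}\xi_q=0$ on $\mathcal D$ for all $q\ne0$.

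Suppose also that $\pi_A$ annihilates the pure $A$-modes of $R_j$ on $\mathcal D$. By (5) and the second fact, we can choose $V_q$, as a fixed smooth linear function of $R_{j,q}$, so that $\Lambda_{\xi_q}V_q=-R_{j,q}$ on $\mathcal D$. Adding $\varepsilon^{j+2}\sum_{q\neq0}V_qe^{iq\cdot\theta}$ to $G$ removes all nonzero modes of $R_j$ on $\mathcal D$. It changes neither the mean of $R_j$ nor the earlier coefficients. Call this operation *cleaning*.

By (R), cleaning achieves $R_0=0$ on $\mathcal D$. Now let $j\ge1$, and suppose that $R_0,\dots,R_{j-1}$ vanish on $\mathcal D$. We remove $R_j$ in two steps.

*Step 1.* For each pure mode $S\,e^{i\ell\theta_A}$ of $R_j$, solve $\frac{i\ell}2\mathcal T_AH=\pi_AS$ with zero initial data. Then $H$ lies in $\mathbb E_A$ and is supported in $\mathcal C_A$. Add $\varepsilon^{j+1}He^{i\ell\theta_A}$ to $G$.

This leaves the earlier coefficients unchanged, and by (7) it cancels $\pi_AS$. There are two further contributions to $R_j$.

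- The tensor $H$ differs by $O(\varepsilon)$ from a section of $\mathbb E_A[Z^\varepsilon]$. This contributes a term in the range of $\Lambda_{\xi_A}$.
- Interaction with the first-order waves contributes mixed modes and, by (Q), multiples of $\xi_A\otimes\xi_A$.

Neither affects the $\pi_A$-parts of the pure modes, so we can clean. Now $R_j$ agrees on $\mathcal D$ with its mean, which we call $S_j(x)$.

*Step 2.* Average the Bianchi identity at order $\varepsilon^j$ over $\theta$. The $\theta$-derivatives have mean zero, and so does the leading oscillating part of the Christoffel symbols. Hence $\operatorname{div}_{\bar g}\hat S_j=0$ on $\mathcal D$.

Take $(r,Y)$ from Proposition 7(b) with source $-S_j$, and add $\varepsilon^j(r,Y)$ to $Z^\varepsilon$. The term of order $\varepsilon^{-1}$ vanishes for every $Z$. So the earlier coefficients are unchanged, and $R_j$ changes by the derivative of $R_0$ in the direction $(r,Y)$.

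By (R), this cancels the mean on $\mathcal D$. The pure modes $\xi_A\odot w$ of $R_0$ have $w=0$ on $\mathcal D$ at $Z=\bar Z$, so their derivatives have the form $\xi_A\odot\dot w$. We can therefore clean again, and obtain $R_j=0$ on $\mathcal D$. ∎

## 7. Exact vacuum metrics

Let $\tilde g$ be (6) evaluated at $\theta_A=u_A[Z^\varepsilon]/\varepsilon$. In this section, $g=g^\varepsilon$ is the reference metric, and $\nabla,\Box,u_A,\xi_A,L_A,F_A$ all refer to $Z^\varepsilon$. They are smooth in $\varepsilon$, and (5) persists for small $\varepsilon$.

A coefficient is called $O(\varepsilon^a)$ if it and all its $(\varepsilon\partial)$-derivatives are bounded by constants times $\varepsilon^a$. Constants may depend on $N$ and $R$, but not on $\varepsilon$. On $M$,
$$\tilde g=g+\varepsilon\sum F_A\cos\theta_A+O(\varepsilon^2),\qquad W(\tilde g)=O(\varepsilon),\qquad\operatorname{Ric}(\tilde g)=O(1).$$
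Fix a cutoff $\zeta$ supported in $\mathcal D$ and equal to $1$ on $\mathcal D'$. Then $\zeta\operatorname{Ric}(\tilde g)=O(\varepsilon^8)$.

### Initial data

Let $(\tilde\gamma,\tilde k)$ be the data of $\tilde g$. Then
$$\tilde k=\bar k+\sum k_A+O(\varepsilon),\qquad k_A=-\tfrac12\xi_A(\nu)F_A\sin\theta_A,$$
where $\bar k$ is the second fundamental form for $\bar g$. There is no matter left to vary, so we let $\mathcal Y$ act on the waves. Put
$$k_Y=\sum_A\frac{\xi_A(Y)}{\xi_A(\nu)}k_A,\qquad\Phi_\varepsilon(U,Y)=\mathsf C\big((\tilde\gamma,\tilde k+k_Y)^U\big)-(1-\zeta)\,\mathsf C(\tilde\gamma,\tilde k).$$

We check the hypotheses of Lemma 6. Terms of order $\varepsilon^{-1}$ could arise only from $R_{\tilde\gamma}$, or from $\operatorname{div}-d\operatorname{tr}$ applied to $\tilde k+k_Y$. They vanish because $F_A$ is trace-free and transverse to $d\varphi_A$. So the coefficients of $\Phi_\varepsilon$ are smooth in $(y,\theta,\varepsilon)$ up to $\varepsilon=0$.

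By (5), the coefficients of $D\Phi_\varepsilon(0)$ converge weakly to their $\theta$-means. The second-order ones converge uniformly, since $\tilde\gamma\to\bar\gamma$. This gives hypotheses 1 and 2.

For hypothesis 3, the first component of $D_Y\Phi_\varepsilon(0)Y$ is
$$\operatorname{tr}\tilde k\operatorname{tr}k_Y-\langle\tilde k,k_Y\rangle\rightharpoonup-\tfrac18\sum\xi_A(Y)\xi_A(\nu)|F_A|^2=-T(Y,\nu).$$
The second component is
$$|\tilde\gamma|^{-1/2}\partial_j\big(|\tilde\gamma|^{1/2}(k_Y)^j_i\big)-\partial_i\operatorname{tr}k_Y-\tfrac12k_Y^{ab}\partial_i\tilde\gamma_{ab}.$$
Its first two terms are bounded and tend weakly to zero. The last tends weakly to $-\frac18\sum\xi_A(Y)\xi_A(\partial_i)|F_A|^2=-T(Y,\partial_i)$.

Since $\Phi_\varepsilon(0)=O(\varepsilon^8)$, Lemma 6 solves $\Phi_\varepsilon=0$ with $\|U\|_{W^{2,4}}+|Y|\lesssim\varepsilon^8$. Applying $(\varepsilon\partial)^j$ to the equation and using the elliptic estimate inductively gives $\|(\varepsilon\partial)^jU\|_{W^{2,4}}\le C_j\varepsilon^8$.

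By (G1), we obtain Cauchy data for a metric $g'=\tilde g+r$ with $r,\partial r=O(\varepsilon^8)$ and $W(g')=W(\tilde g)$ on $\Sigma_0$. They satisfy the vacuum constraints on $\mathcal D'\cap\Sigma_0$.

### Evolution

With these data, we solve
$$P(g')+\tfrac12\mathcal L_{W(\tilde g)}g'=(1-\zeta)\operatorname{Ric}(\tilde g). \tag{8}$$
By (G2), a solution close to $\tilde g$ is vacuum on $\mathcal D'$. The metric $\tilde g$ solves (8) up to $O(\varepsilon^8)$.

Put $\tilde\Box=\tilde g^{\alpha\beta}\nabla_\alpha\nabla_\beta$. By (3), the linearization of (8) at $\tilde g$, multiplied by $-2$, is
$$\mathcal Ar=\tilde\Box r+\varepsilon^{-1}\sum_Ar(L_A,L_A)F_A\cos\theta_A-2\sum_AQ_g(\xi_A\otimes F_A,\nabla r)\sin\theta_A+O(\varepsilon)\nabla r+O(1)r. \tag{9}$$
Because of the term of size $\varepsilon^{-1}$, the usual energy estimate is not uniform in $\varepsilon$. The following estimate is.

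**Proposition 10.** *For every smooth symmetric tensor $r$,*
$$\|r\|_0(t)\le C\|r\|_1(0)+C\int_0^t\|\mathcal Ar\|_0 .$$

*Proof.* Let $\Pi$ be a Friedrichs mollifier on $\Sigma$ at scale $\varepsilon$. For functions $v$, we claim that
$$\|(1-\Pi)v\|_0\lesssim\varepsilon\|v\|_1,\qquad[\Pi v]_g+\varepsilon\|\Pi v\|_2\lesssim\|v\|_1+\|\tilde\Box v\|_0. \tag{10}$$
The first bound is standard. For the second, divide $\tilde\Box$ by $\tilde g^{00}$. The coefficients are uniformly Lipschitz, so Friedrichs' commutator lemma bounds $\|\tilde\Box\Pi v\|_0$ by the right side. Next, $\varepsilon\|\partial_y\partial\Pi v\|_0\lesssim\|v\|_1$, and $\partial_t^2\Pi v$ is recovered from $\tilde\Box\Pi v$. Finally, $\Box-\tilde\Box=O(\varepsilon)\nabla^2$. This proves (10).

For functions $\sigma_A,\tau_A$ on the tubes, with $\tau_A$ supported in $\operatorname{supp}F_A$, put
$$\mathcal K_0=\sum_A\big(\sigma_AF_A\sin\theta_A+\tau_A\,\xi_A\otimes\xi_A\cos2\theta_A\big).$$
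Both $F_A$ and $\xi_A\otimes\xi_A$ are trace-free and annihilate $L_A$, and they are orthogonal to each other. Using (9), (Q), $\mathcal T_AF_A=0$ and $\nabla_{L_A}\xi_A=0$, we find
$$\begin{aligned}\mathcal A\mathcal K_0={}&\varepsilon^{-1}\sum_A\Big(2(L_A\sigma_A)F_A\cos\theta_A-\big(2\mathcal T_A\tau_A+c\rho_A\sigma_A\big)\xi_A\otimes\xi_A\sin2\theta_A\Big)\\&+\varepsilon^{-1}\sum_{q\text{ mixed},\ |q|\le3}M_qe^{iq\cdot\theta}+\mathrm{Err}.\end{aligned}$$
Here $c$ is a universal constant, and $M_q$ is linear in the undifferentiated $\sigma_A,\tau_A$, with uniformly smooth coefficients. The error satisfies
$$\|\mathrm{Err}\|_0\lesssim\Theta:=\sum_A\big([\sigma_A]_g+[\tau_A]_g+\varepsilon\|\sigma_A\|_2+\varepsilon\|\tau_A\|_2\big).$$
Indeed, second derivatives of $\sigma_A$ and $\tau_A$ occur only through $\Box$ or with a factor $O(\varepsilon)$.

By (5), we may define
$$\mathcal K=\mathcal K_0+\varepsilon\sum_q|\xi_q|^{-2}M_qe^{iq\cdot\theta}.$$
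Then $\mathcal A\mathcal K$ has the same expression as $\mathcal A\mathcal K_0$ without the mixed modes, and with the same bound on the error.

Choose cutoffs $\chi_A$ in the tubes, constant along the rays and equal to $1$ on $\operatorname{supp}F_A$. Given $r$, put $h=r-\mathcal K$ and $v_A=\chi_Ah(L_A,L_A)$, where $\sigma_A,\tau_A$ solve
$$2L_A\sigma_A=-\chi_A\Pi v_A,\qquad2\mathcal T_A\tau_A=-c\rho_A\sigma_A,\qquad\sigma_A=\tau_A=0\ \text{ on }\Sigma_0 .$$
This is a linear transport system for $(\sigma,\tau)$ whose coupling terms are bounded on every Sobolev space. It therefore has a smooth solution, with the required supports.

In $\mathcal Ar=\mathcal Ah+\mathcal A\mathcal K$, the only remaining term with a factor $\varepsilon^{-1}$ is
$$\varepsilon^{-1}\sum_A\big((1-\Pi)v_A\big)F_A\cos\theta_A.$$
By (10), it follows that
$$\|\tilde\Box h\|_0\lesssim\|\mathcal Ar\|_0+\|h\|_1+\Theta .$$
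Lemma 4, the ordinary transport estimate with two derivatives, (10), and the energy estimate for $\tilde\Box$ together give
$$(\Theta+\|h\|_1)(t)\lesssim(\Theta+\|h\|_1)(0)+\int_0^t\big(\Theta+\|h\|_1+\|\tilde\Box h\|_0\big).$$
Since $\sigma_A,\tau_A$ vanish initially, their equations give $(\Theta+\|h\|_1)(0)\lesssim\|r\|_1(0)$. Now apply Gronwall's inequality and use $\|r\|_0\lesssim\|h\|_0+\Theta$. ∎

**Proposition 11.** *For small $\varepsilon$, equation (8) has a smooth solution $g'=\tilde g+r$ on $M$ with $\|r\|_{C^1}\lesssim\varepsilon^4$. It is vacuum on $\mathcal D'$.*

*Proof.* Put $\mathcal E(t)=\sum_{j\le5}\|(\varepsilon\partial)^jr\|_1$. The equation has the form
$$g'^{\alpha\beta}\nabla_\alpha\nabla_\beta r=O(1)\nabla r+O(\varepsilon^{-1})r+O(\varepsilon^8),$$
with coefficients depending smoothly on $(r,\nabla r)$. Using it for the higher time derivatives on $\Sigma_0$, we get $\mathcal E(0)\lesssim\varepsilon^8$.

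Assume $\mathcal E\le\varepsilon^6$ on an interval $[0,t_*]$. By Sobolev embedding, $|(\varepsilon\partial)^jr|+|(\varepsilon\partial)^j\partial r|\lesssim\varepsilon^4$ for $j\le3$. Commute the equation with $(\varepsilon\partial)^j$, $j\le5$. Since $\varepsilon\partial\tilde g=O(\varepsilon)$, the energy estimate gives
$$\mathcal E(t)\lesssim\varepsilon^8+\int_0^t\big(\mathcal E+\varepsilon^{-1}\|r\|_0\big).$$

On the other hand,
$$|\mathcal Ar|\lesssim\varepsilon^8+|r||\nabla^2r|+|\nabla r|^2+\varepsilon^{-1}|r|^2,$$
so $\|\mathcal Ar\|_0\lesssim\varepsilon^8+\varepsilon^3\mathcal E$. Proposition 10 then gives $\varepsilon^{-1}\|r\|_0\lesssim\varepsilon^7+\int_0^t\mathcal E$.

By Gronwall's inequality, $\mathcal E\lesssim\varepsilon^7$. This improves the assumption for small $\varepsilon$, so the solution extends smoothly to $M$. It is vacuum on $\mathcal D'$ by (G2). ∎

## 8. Proof of Theorem 1

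Take solutions $(\bar g_n,m_n)$ from Proposition 8 with $\bar g_n\to g_0$ in $C^1$ and with uniformly bounded stress tensors. For each $n$, carry out §§6–7 with $d\ge2n$. This gives metrics $g_{n,\varepsilon}$, vacuum on $\mathcal D'$, such that, uniformly on $M$ as $\varepsilon\to0$,
$$g_{n,\varepsilon}=\bar g_n+o(1),\qquad\partial g_{n,\varepsilon}=\partial\bar g_n-\sum_A\xi_A\otimes F_A\sin\theta_A+o(1).$$
Here $\xi_A$ and $F_A$ are evaluated at $\bar Z$, and $\theta_A-u_A[\bar Z]/\varepsilon$ converges in $C^\infty$.

It remains to bound the sum independently of the number of beams. Measure tensors with a fixed Riemannian metric on $M$. The frames $e_1,e_2$ are parallel along rays from a compact family, for metrics in $\mathcal U$, so they are uniformly bounded. Hence
$$\sum_A|\xi_A\otimes F_A|^2\le C\sum_A\rho_A|\xi_A|^2\le C'\,|T[\bar g_n,m_n]|\le C'',$$
with constants independent of $n$.

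Let $p\le n$ be a positive integer. By (5), every nonconstant mode of $|\sum\xi_A\otimes F_A\sin\theta_A|^{2p}$ has a nonstationary phase. So, as $\varepsilon\to0$, the integral of this function over $M$ tends to the integral of its mean over $\mathbb T^N$. On $\mathbb T^N$, the functions $\sin\theta_A$ are independent, symmetric and bounded by one. By Khintchine's inequality, the mean is at most
$$C_p\Big(\sum_A|\xi_A\otimes F_A|^2\Big)^p\le C_p' .$$

Choose $\varepsilon_n$ so small that the $o(1)$ terms, and the errors in these integrals for all $p\le n$, are less than $1/n$. Put $g_n=g_{n,\varepsilon_n}$.

The metrics $g_n$ are smooth and vacuum on the neighbourhood $\mathcal D'$ of $K$. They converge uniformly to $g_0$ and are bounded in $W^{1,2p}$ for every $p$. Therefore $\partial g_n\rightharpoonup\partial g_0$ in $L^p$ for every $p<\infty$. ∎
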